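\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\XX}{{\boldsymbol{X}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ap}{\mathsf{ap}}
\newcommand{\sym}{\mathrm{sym}}
\let\div\undefined
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\RCD}{RCD}
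\DeclareMathOperator{\Test}{Test}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}

\begin{document}

\title[Lagrangian flows on $\RCD(K,N)$ spaces at the $L^1$ endpoint]{Optimal slope estimates for Lagrangian flows on $\RCD(K,N)$ spaces at the $L^1$ endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study flows of vector fields with bounded divergence and merely integrable symmetric derivative on arbitrary, possibly collapsed, $\RCD(K,N)$ spaces. We prove that the flow is Lusin--Lipschitz, that almost every trajectory stays in the regular set at all times, and that the approximate slopes of the flow are controlled by the extreme eigenvalues of the symmetric derivative exactly as on a smooth manifold. The exponents are optimal for each vector field.

This improves a theorem of Bru\'e, Deng and Semola, which concerns noncollapsed spaces and square integrable derivatives. The main tool is a weak type $(1,1)$ estimate for averages over tubes around trajectories.
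\end{abstract}

\maketitle

\section{Introduction and main results}

Bru\'e, Deng and Semola proved in \cite[Theorem 1.6]{BDS} that, on a noncollapsed $\RCD(K,N)$ space, the infinitesimal distortion of the flow of a Sobolev vector field is controlled by the integral of some $L^2$ function along the trajectories. We improve this result in three respects:
\begin{itemize}
\item the symmetric derivative of the field is only required to be in $L^1$, in space and in time;
\item the noncollapsing assumption is removed, also from the statement that trajectories meet only regular points;
\item the best controlling function is identified, for every vector field.
\end{itemize}

Throughout, $(X,\dist,\m)$ is an $\RCD(K,N)$ space with $N<\infty$, with full support, and not reduced to a point. By \cite{MN,BS} there is an integer $n$ such that $\m$-a.e.\ point is \emph{regular}, meaning that its only measured tangent cone is $\R^n$ with a multiple of the Lebesgue measure. We use the calculus of \cite{Gigli}. The tangent module has dimension $n$, see \cite{GP}. Fixing an orthonormal frame, we regard vector fields and $2$-tensors as Borel maps into $\R^n$ and $\R^{n\times n}$.

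\subsection*{Vector fields with integrable deformation and their flows}
Let $\Test(X)$ be the space of bounded Lipschitz functions $f\in D(\Delta)$ with $\Delta f\in W^{1,2}(X)$, and write $b(f)=b\cdot\nabla f$. The next definition differs from that of the space $H^{1,2}_{C,s}(TX)$ in \cite{BDS} only in that $L^2$ is replaced by the larger space $L^1+L^\infty$ in the condition on $S$.

\begin{definition}
We write $b\in LD(TX)$ if $b\in L^2(TX)$, $\div b\in L^2$, and there is a symmetric tensor $S=:\nabla_{\sym}b$ with $|S|\in L^1+L^\infty$ such that, for all $h,f_1,f_2\in\Test(X)$,
\begin{equation}\label{eq:def}
2\int hS(\nabla f_1,\nabla f_2)\di\m=\int\big\{\div(hb)\nabla f_1\cdot\nabla f_2-b(f_2)\div(h\nabla f_1)-b(f_1)\div(h\nabla f_2)\big\}\di\m .
\end{equation}
\end{definition}

For a time dependent field we denote by $\lambda^-_t$ and $\lambda^+_t$ the least and the greatest eigenvalue of $S_t=\nabla_{\sym}b_t$, and by $g_t=\max\{|\lambda_t^-|,|\lambda_t^+|\}$ its operator norm. Borel representatives on $[0,T]\times X$ are fixed once and for all.

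\begin{assumption}\label{ass}
The field $b\in L^1(0,T;L^2(TX))$ satisfies $b_t\in LD(TX)$ for a.e.\ $t$, and
\[
\div b\in L^1(0,T;L^2\cap L^\infty),\qquad g\in L^1((0,T)\times X)+L^1(0,T;L^\infty).
\]
We set $L:=\exp\int_0^T\|\div b_t\|_{L^\infty}\di t$.
\end{assumption}

The condition on $g$ means that $(g_t-\Lambda(t))_+$ is integrable on $(0,T)\times X$ for some nonnegative $\Lambda\in L^1(0,T)$. Adding a constant to $\Lambda$ makes this integral as small as we wish. The condition holds if $g\in L^1(0,T;L^p)$ for some $p\in[1,\infty]$, with $\Lambda(t)=\|g_t\|_{L^p}$.

\begin{definition}[\cite{AT}]\label{def:RLF}
A Borel map $\XX:[0,T]\times X\to X$ is a \emph{Regular Lagrangian flow} of $b$ if:
\begin{enumerate}
\item for every $x$, the curve $t\mapsto\XX_t(x)$ is continuous and starts at $x$;
\item $(\XX_t)_*\m\le C\m$ for some constant $C$ and all $t$;
\item for each Lipschitz function $f$ and $\m$-a.e.\ $x$, the function $t\mapsto f(\XX_t(x))$ is absolutely continuous, with derivative $b_t(f)(\XX_t(x))$.
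\end{enumerate}
\end{definition}

Under Assumption \ref{ass} the flow exists and is unique, see Proposition \ref{prop:flow}. We denote by $\XX_{s,t}$ the flow started at time $s$.

\subsection*{Regularity of the flow}
In $\R^n$, flows of $W^{1,p}$ fields with $p>1$ are Lipschitz outside sets of small measure \cite{ALM,CDL}, and the argument of \cite{CDL} also covers gradients in $L\log L$. For $W^{1,1}$ and $BV$ fields, \cite{LBL,BDN} give differentiability in measure, which is a strictly weaker property \cite{AM}; see \cite[Section 4]{BCJ} for a recent account.

On $\RCD(K,N)$ spaces, Lusin--Lipschitz estimates with respect to a quasi-distance built from the Green function were proved in \cite{BS} for $\nabla_\sym b\in L^2$. The finer result of \cite{BDS} is phrased in terms of the following notion.

\begin{definition}[\cite{BDS}]
Let $\Phi:X\to X$ be a Borel map which is Lipschitz on a set $G\ni x$ having density one at $x$. The lower and upper \emph{approximate slopes} of $\Phi$ at $x$ are
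\[
\ap_-|D\Phi|(x):=\liminf_{G\ni y\to x}\frac{\dist(\Phi(x),\Phi(y))}{\dist(x,y)},\qquad
\ap_+|D\Phi|(x):=\limsup_{G\ni y\to x}\frac{\dist(\Phi(x),\Phi(y))}{\dist(x,y)} .
\]
They do not depend on $G$.
\end{definition}

Suppose that $\m=\mathcal H^N$ and that $b\in L^2(0,T;H^{1,2}_{C,s}(TX))$ is bounded, has bounded divergence and is supported in a ball. Then \cite[Theorem 1.6]{BDS} states that, for each $s$ and a.e.\ $x$, all the points $\XX_{s,t}(x)$ are regular and $|\log\ap_\pm|D\XX_{s,t}|(x)|\le\int_s^th_r(\XX_{s,r}(x))\di r$. The function $h\in L^1(0,T;L^2)$ comes from maximal estimates for the Green function, and its norm is bounded with a constant depending on $K$, $N$ and the ball. In the same setting, and with the full covariant derivative in $L^2$, Caputo, Gigli and Pasqualetto \cite{CGP} went on to differentiate in time the differential of the flow and to construct parallel transport.

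Our main result is the following.

\begin{theorem}\label{th:main}
Let $(X,\dist,\m)$ be any $\RCD(K,N)$ space with $N<\infty$, and let $b$ satisfy Assumption \ref{ass}. There are representatives of the flows $\XX_{s,t}$ such that, for $\m$-a.e.\ $x$, we have $\XX_{s,t}(\XX_s(x))=\XX_t(x)$ for all $s\le t$ and the following hold.
\begin{itemize}
\item[(i)] For all $0\le s\le t\le T$ the approximate slopes of $\XX_{s,t}$ at $\XX_s(x)$ are defined, and
\begin{equation}\label{eq:main}
e^{\int_s^t\lambda^-_r(\XX_r(x))\di r}\le\ap_-|D\XX_{s,t}|(\XX_s(x))\le\ap_+|D\XX_{s,t}|(\XX_s(x))\le e^{\int_s^t\lambda^+_r(\XX_r(x))\di r}.
\end{equation}
\item[(ii)] The point $\XX_t(x)$ is regular for every $t\in[0,T]$.
\item[(iii)] For a.e.\ $s\in(0,T)$,
\begin{equation}\label{eq:opt}
\lim_{t\downarrow s}\frac{\log\ap_\pm|D\XX_{s,t}|(\XX_s(x))}{t-s}=\lambda_s^\pm(\XX_s(x)).
\end{equation}
\end{itemize}
\end{theorem}

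Since $\XX_s$ maps sets of full measure to sets of full measure, the conclusion of \cite{BDS} holds with $h=g$. No geometric constant and no divergence term appears, and one exceptional set serves all initial times. By (iii), any locally integrable function that can replace $\lambda^+$ in \eqref{eq:main} is at least $\lambda^+$ almost everywhere, and symmetrically for $\lambda^-$. The autonomous part of \cite[Theorem 1.6]{BDS} improves accordingly.

\begin{corollary}\label{cor:aut}
If moreover $b$ is independent of time, there is a function $h\ge0$ such that, for $\m$-a.e.\ $x$,
\[
e^{-th(x)}\le\ap_-|D\XX_t|(x)\le\ap_+|D\XX_t|(x)\le e^{th(x)}\qquad\text{for all }t\in[0,T].
\]
It satisfies $\|h\|_{L^p}\le C(p,L)\|g\|_{L^p}$ for $1<p\le\infty$, and $\|h\|_{L^{1,\infty}}\le C(L)\|g\|_{L^1}$.
\end{corollary}

At the $L^1$ endpoint the first difficulty is to show that the slopes are defined at all. This is settled by a quantitative Lusin--Lipschitz estimate.

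\begin{theorem}\label{th:lusin}
There is $C=C(K,N,L)$ with the following property. Let $b$ satisfy Assumption \ref{ass}, let $\Lambda\in L^1(0,T)$ be nonnegative, and set $\ell:=\exp\big(C+C\int_0^T\Lambda\di t\big)$. Then there is a Borel set $G$ with
\[
\m(X\setminus G)\le C\int_0^T\!\!\int_X(g_t-\Lambda(t))_+\di\m\di t
\]
such that, for all $x,y\in G$, $s,t\in[0,T]$ and $0<r\le1$,
\begin{align}
\dist(\XX_t(x),\XX_t(y))\wedge1&\le\ell\,\big(\dist(\XX_s(x),\XX_s(y))\wedge1\big),\label{eq:lusin}\\
\m(B_r(\XX_t(x)))&\le\ell\,\m(B_r(\XX_s(x))).\label{eq:vol}
\end{align}
\end{theorem}

\begin{remark}
No estimate of the form \eqref{eq:main} survives if $\nabla_\sym b$ is only a measure. On $\R^2/\mathbb Z^2$ consider the divergence free field $b=(1,\mathbf 1_{(0,1/2)}(x_1))$. If a trajectory crosses exactly one jump line during $(s,t)$, the differential of $\XX_{s,t}$ along it is a shear of norm $(1+\sqrt5)/2$, however small $t-s$ is.
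\end{remark}

\begin{remark}
Once $\m(X\setminus G)\le\eps$ is prescribed, our constant $\ell$ depends on the equi-integrability of $g$, unless $\|g\|_{L^1}$ is small. A bound $\ell\le e^{C_\eps(1+\|g\|_{L^1})}$ is impossible. Indeed, by the argument of \cite{CDL} it would give Bressan's mixing conjecture for divergence free fields, which was disproved by Bou-Rabee and Cooperman \cite{BRC}. We do not decide whether some other bound in terms of $\|g\|_{L^1}$ alone holds on $\RCD(K,N)$ spaces.
\end{remark}

Let us describe the method. The arguments of \cite{CDL,BS,BDS} take a maximal function of the derivative at each time and then integrate in time, which is not possible in $L^1$. We first integrate over a tube around a trajectory, and then take the supremum over the radius. Each trajectory is stopped as soon as one of these tube averages reaches a small threshold. Up to that time all scales are under control, and an induction on scales shows that the trajectories which \emph{ever} enter the tube have total measure comparable to that of one cross-section. This bound takes the place of the engulfing property of balls in Vitali's covering argument.

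Several ingredients come from earlier work. Induction on scales through the segment inequality is due to Colding--Naber \cite{CN} and Kapovitch--Wilking \cite{KW}, and was brought to $\RCD$ spaces in \cite{Deng,BDS}. Yang \cite{Yang} proved a covering lemma for tubes around mollified Euclidean flows, under a smallness condition on the maximal function of the gradient. Estimates of the flux through the side of a tube are central in \cite{BB}. The use of equi-integrability to split the derivative appears, for instance, in \cite{BC}.

\subsection*{Plan of the paper}
Section \ref{sec:flow} adapts the well-posedness theory of \cite{AT} to Assumption \ref{ass}. In Section \ref{sec:var} we differentiate the distance between two trajectories. Section \ref{sec:max} contains the maximal estimate and a Lebesgue differentiation theorem along trajectories. Theorems \ref{th:lusin} and \ref{th:main} are proved in Sections \ref{sec:lusin} and \ref{sec:main}.

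\section{Existence and uniqueness of the flow}\label{sec:flow}

In this section we check that the commutator method of Ambrosio and Trevisan works when the deformation is only integrable.

\begin{proposition}\label{prop:flow}
Under Assumption \ref{ass}, $b$ has a unique Regular Lagrangian flow, and
\begin{equation}\label{eq:compr}
L^{-1}\m\le(\XX_t)_*\m\le L\m\qquad\text{for all }t\in[0,T].
\end{equation}
For each $t$ there is a Borel map $Y_t$ with $(Y_t)_*\m\le L\m$ and $\XX_t\circ Y_t=\mathrm{id}$ $\m$-a.e.
\end{proposition}

Let $P_s$ be the heat flow. If $u\in L^2\cap L^\infty$, then $P_su\in\Test(X)$ for $s>0$, and $\|\nabla P_su\|_{L^\infty}\le C(K)s^{-1/2}\|u\|_{L^\infty}$ for $s\le1$.

Approximating $h$ by $P_sh$, we extend \eqref{eq:def} to Lipschitz functions $h$ with bounded support. Using $1$-Lipschitz cut-off functions, we then extend it to $h\equiv1$. Moreover, if $\chi$ is Lipschitz with bounded support, then \eqref{eq:def} with $\chi h$ in place of $h$ shows that $\chi b\in LD(TX)$ and
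\begin{equation}\label{eq:cutoff}
\nabla_\sym(\chi b)=\chi S+\tfrac12(\nabla\chi\otimes b+b\otimes\nabla\chi).
\end{equation}

The next identity is the one behind \cite[Lemma 5.8]{AT}.

\begin{lemma}\label{lem:heat}
Let $b\in LD(TX)$, $u,w\in L^2\cap L^\infty$ and $\tau>0$. Set $u_s=P_su$, $w_s=P_{\tau-s}w$ and $F(s)=\int w_s\,b(u_s)\di\m$. Then $F$ is continuous on $(0,\tau]$, locally Lipschitz on $(0,\tau)$, and
\begin{equation}\label{eq:heat}
F'(s)=2\int S(\nabla u_s,\nabla w_s)\di\m-\int\div b\,\big(\nabla u_s\cdot\nabla w_s+w_s\Delta u_s\big)\di\m .
\end{equation}
\end{lemma}

\begin{proof}
The curve $u_s$ is $C^1$ in $W^{1,2}$ for $s>0$. The curve $w_s$ is bounded in $L^\infty$, continuous in $L^2$, and $C^1$ in $L^2$ for $s<\tau$. Hence $F$ is continuous, and
\[
F'(s)=\int\big\{w_s\,b(\Delta u_s)-\Delta w_s\,b(u_s)\big\}\di\m=-\int\big\{b(w_s)\Delta u_s+b(u_s)\Delta w_s+\div b\,w_s\Delta u_s\big\}\di\m ,
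\]
which is locally bounded. Now apply \eqref{eq:def} with $h\equiv1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
We use the following facts, which require only our assumptions on $b$ and $\div b$; see \cite[Section 4]{AT} and \cite[Theorems 7.7 and 7.8]{ATnotes}. For every nonnegative $\rho_0\in L^1\cap L^\infty$, the equation $\partial_t\rho+\div(\rho b)=0$ has a weakly continuous nonnegative solution in $L^\infty(0,T;L^1\cap L^\infty)$ with $\|\rho_t\|_{L^\infty}\le L\|\rho_0\|_{L^\infty}$. If solutions in this space are unique, then there is a unique Regular Lagrangian flow, and $(\XX_t)_*\m\le L\m$. In that case, every finite measure on integral curves of $b$ whose time marginals are bounded by a multiple of $\m$ is concentrated on the trajectories of $\XX$.

Let $\rho$ be the difference of two solutions with the same initial datum. Since $\rho b\in L^1(0,T;L^2(TX))$, the curve $t\mapsto P_{\tau/2}\rho_t$ is absolutely continuous in $L^2$. Lemma \ref{lem:heat} with $u=w=\rho_t$ gives, for a.e.\ $t$,
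\[
\frac12\frac{\di}{\di t}\|P_{\tau/2}\rho_t\|_{L^2}^2=F(\tau)=-\frac12\int\div b_t\,(P_{\tau/2}\rho_t)^2\di\m+\int_{\tau/2}^\tau F'(s)\di s .
\]
Set $k_s=\sqrt s\,|\nabla P_s\rho_t|$. The last term is bounded in absolute value by
\[
\int_{1/2}^1\left\{\frac{1}{\sqrt{a(1-a)}}\int(2g_t+|\div b_t|)\,k_{a\tau}k_{(1-a)\tau}\di\m+\|\div b_t\|_{L^\infty}\|\rho_t\|_{L^2}\|\tau\Delta P_{a\tau}\rho_t\|_{L^2}\right\}\di a .
\]
The functions $k_s$, $s\le1$, are bounded in $L^\infty$. By the spectral theorem, $\|k_s\|_{L^2}$ and $\|s\Delta P_s\rho_t\|_{L^2}$ are at most $\|\rho_t\|_{L^2}$ and tend to $0$ as $s\downarrow0$. So the expression above tends to $0$ as $\tau\downarrow 0$, and it is dominated by a constant times $\|g_t\|_{L^1+L^\infty}+\|\div b_t\|_{L^\infty}$. In the limit,
\[
\|\rho_t\|_{L^2}^2\le\int_0^t\|\div b_s\|_{L^\infty}\|\rho_s\|_{L^2}^2\di s ,
\]
and $\rho=0$ by Gronwall's lemma.

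The same applies to the field $(-b_{t-s})_{s\in[0,t]}$. Let $Y_t$ be its flow at the final time. The reversed trajectories of this flow are integral curves of $b$ on $[0,t]$ with bounded compression, so $\XX_t\circ Y_t=\mathrm{id}$ a.e. Finally $\m=(\XX_t)_*(Y_t)_*\m\le L(\XX_t)_*\m$.
\end{proof}

\section{First variation of the distance between trajectories}\label{sec:var}

We extend to our class of fields the first variation estimates of \cite[Section 3]{Deng} and \cite[Section 4]{BDS}, keeping track of signs and directions. As there, the underlying tool is the work of Gigli and Tamanini \cite{GT}.

Fix a Borel selection $\gamma_{xy}:[0,1]\to X$ of constant speed geodesics from $x$ to $y$, and set
\[
\F f(x,y):=\int_0^1f(\gamma_{xy}(s))\di s .
\]
For each $x$ the geodesic is unique for $\m$-a.e.\ $y$, see \cite{GRS}. In particular $\gamma_{yx}(s)=\gamma_{xy}(1-s)$ for a.e.\ $(x,y)$. For $r\le R$, $0<s\le1$, $f\ge0$ and $C=C(K,N,R)$ we have the doubling, measure contraction and segment inequalities
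\begin{gather}
\m(B_{2r}(x))\le C\m(B_r(x)),\qquad(\gamma_{x\,\cdot}(s))_*(\m|_{B_r(x)})\le Cs^{-N}\m,\label{eq:mcp}\\
\int_{B_r(x)}\int_{B_r(x)}\F f\di\m\di\m\le C\,\m(B_r(x))\int_{B_{2r}(x)}f\di\m .\label{eq:seg}
\end{gather}
The last one goes back to \cite{CC}, and follows from \eqref{eq:mcp} by cutting the geodesics at their midpoints.

From now on we write
\[
\delta_t(x,y):=\dist(\XX_t(x),\XX_t(y)).
\]
Given a sign $\sigma=\pm1$ and a Lipschitz function $\zeta$ with bounded support, let $\lambda_t^{\sigma,\zeta}$ be the least eigenvalue of $\sigma S_t-\nabla\zeta\otimes\nabla\zeta$. Thus $\lambda^{1,0}=\lambda^-$ and $\lambda^{-1,0}=-\lambda^+$. Nonzero functions $\zeta$ will be needed only for \eqref{eq:opt}.

\begin{proposition}\label{prop:var}
Fix $\sigma$ and $\zeta$. For $\m\times\m$-a.e.\ $(x,y)$ the function $t\mapsto\delta_t=\delta_t(x,y)$ is absolutely continuous and, for a.e.\ $t$,
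\begin{equation}\label{eq:var}
\sigma\,\delta_t\,\partial_t\delta_t\ge\delta_t^2\,\F\lambda_t^{\sigma,\zeta}(\XX_t(x),\XX_t(y))+|\zeta(\XX_t(x))-\zeta(\XX_t(y))|^2 .
\end{equation}
In particular
\begin{equation}\label{eq:absvar}
|\partial_t\delta_t|\le\delta_t\,\F g_t(\XX_t(x),\XX_t(y)).
\end{equation}
\end{proposition}

\subsection{Differentiation along Wasserstein geodesics}
Let $(\mu_s)_{s\in[0,1]}$ be the $W_2$-geodesic between two probability measures with bounded densities and bounded supports. Its velocity is $v_s=\nabla\phi_s$, where $(s-s')\phi_s$ is a Kantorovich potential from $\mu_s$ to $\mu_{s'}$ for some $s'\ne s$. It is independent of these choices $\mu_s$-a.e. By \cite[Theorem 1.1]{GT}, along almost every geodesic $\gamma$ of the optimal plan,
\begin{equation}\label{eq:first}
(\zeta\circ\gamma)'(s)=(\nabla\zeta\cdot v_s)(\gamma(s))\qquad\text{for a.e.\ }s .
\end{equation}

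We need the following results on entropic interpolation from \cite{GT}; they are summarized in the introduction of that paper. For $\eps\in(0,1)$ there are nonnegative $u^\eps,w^\eps\in L^1\cap L^\infty$ such that, setting
\[
\varphi^\eps_s=\eps\log P_{\eps s/2}u^\eps,\qquad\psi^\eps_s=\eps\log P_{\eps(1-s)/2}w^\eps,\qquad\rho^\eps_s=e^{(\varphi_s^\eps+\psi_s^\eps)/\eps},
\]
the following hold on each interval $[s_0,s_1]\subset(0,1)$.
\begin{itemize}
\item[(a)] The $\rho_s^\eps$ are uniformly bounded probability densities. For each $s$ they converge weakly$^*$ in $L^\infty$ to the density of $\mu_s$ as $\eps\downarrow0$.
\item[(b)] The functions $\varphi_s^\eps,\psi_s^\eps$ are Lipschitz on bounded sets, uniformly in $\eps$ and $s$. Along a sequence $\eps\downarrow0$ they converge in $W^{1,2}_{\rm loc}$, for each $s$, to functions $\varphi_s,\psi_s$ with $-\nabla\varphi_s=\nabla\psi_s=v_s$ $\mu_s$-a.e.
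\item[(c)] $\sup_\eps\int_{s_0}^{s_1}\!\int(|\Delta\varphi_s^\eps|^2+|\Delta\psi_s^\eps|^2)\rho_s^\eps\di\m\di s<\infty$.
\end{itemize}

\begin{lemma}\label{lem:geo}
For $b\in LD(TX)$ and $0<s_0<s_1<1$,
\[
\int b\cdot v_{s_1}\di\mu_{s_1}-\int b\cdot v_{s_0}\di\mu_{s_0}=\int_{s_0}^{s_1}\!\!\int S(v_s,v_s)\di\mu_s\di s .
\]
\end{lemma}

\begin{proof}
The supports of the $\mu_s$ lie in a common ball. By \eqref{eq:cutoff} we may therefore assume that $b$ and $S$ have bounded support, so that $|S|\in L^1$. In the present notation \eqref{eq:heat} reads
\begin{equation}\label{eq:entropic}
\begin{split}
\frac{\di}{\di s}\int b(\varphi_s^\eps)\rho_s^\eps\di\m={}&\int S(\nabla\varphi_s^\eps,\nabla\psi_s^\eps)\rho_s^\eps\di\m\\
&-\frac12\int\div b\,\big\{\nabla\varphi_s^\eps\cdot\nabla(\varphi_s^\eps+\psi_s^\eps)+\eps\Delta\varphi_s^\eps\big\}\rho_s^\eps\di\m .
\end{split}
\end{equation}
Since $\rho_s^\eps$ is a product of two functions in $D(\Delta)$,
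\[
0=\eps^2\int\Delta\rho_s^\eps\di\m=\int\big\{|\nabla(\varphi_s^\eps+\psi_s^\eps)|^2+\eps\Delta(\varphi_s^\eps+\psi_s^\eps)\big\}\rho_s^\eps\di\m .
\]
So (c) gives $\int_{s_0}^{s_1}\!\int|\nabla(\varphi_s^\eps+\psi_s^\eps)|^2\rho_s^\eps\di\m\di s=O(\eps)$.

Integrate \eqref{eq:entropic} over $[s_0,s_1]$. The term containing $\div b$ tends to $0$, by this estimate, (a)--(c) and the Cauchy--Schwarz inequality. By (b) and dominated convergence, $b(\varphi_s^\eps)$ and $S(\nabla\varphi_s^\eps,\nabla\psi_s^\eps)$ converge strongly in $L^1(\m)$, with norms bounded uniformly in $s$. By (a) we can pass to the limit in the remaining terms.
\end{proof}

\subsection{Proof of Proposition \ref{prop:var}}
Write $\dist_x=\dist(x,\cdot)$. Choose a Borel function $U_t(x,y)$ with $U_t(x,\cdot)=b_t(\dist_x^2/2)$ $\m$-a.e., for a.e.\ $(t,x)$. By Definition \ref{def:RLF} and Fubini's theorem,
\begin{equation}\label{eq:partial}
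\frac{\di}{\di t}\,\frac12\dist^2(x,\XX_t(w))=U_t(x,\XX_t(w))\qquad\text{for a.e.\ }(t,x,w).
\end{equation}
In the first two steps $t\in(0,T)$ is fixed outside a null set, and $z=\gamma_{xy}(1/2)$.

\emph{Step 1: half of a geodesic.} Fix $x$ outside a null set, and a bounded Borel set $A$ of positive measure. Let $\mu_s=(\gamma_{x\,\cdot}(s))_*(\m|_A)/\m(A)$. On $[1/4,1]$ this is a $W_2$-geodesic with uniformly bounded densities, by \eqref{eq:mcp}, and its velocity is $v_s=\nabla\dist_x^2/(2s)$. Lemma \ref{lem:geo} is invariant under affine changes of the parameter, so we can apply it on $[1/2,s_1]$. We then let $s_1\uparrow1$, using that the densities are weakly$^*$ continuous in $s$. As $A$ is arbitrary,
\[
U_t(x,y)-2U_t(x,z)=\int_{1/2}^1S_t(v_s,v_s)(\gamma_{xy}(s))\di s\qquad\text{for a.e.\ }y .
\]
Now $\sigma S_t(v,v)\ge\lambda_t^{\sigma,\zeta}|v|^2+(\nabla\zeta\cdot v)^2$, and $|v_s|(\gamma_{xy}(s))=\dist(x,y)$ for a.e.\ $(s,y)$. By \eqref{eq:first} and Jensen's inequality, for a.e.\ $(x,y)$,
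\begin{equation}\label{eq:half}
\sigma\big(U_t(x,y)-2U_t(x,z)\big)\ge\dist^2(x,y)\int_{1/2}^1\lambda_t^{\sigma,\zeta}(\gamma_{xy}(s))\di s+2|\zeta(y)-\zeta(z)|^2 .
\end{equation}

\emph{Step 2: cancellation at the midpoint.} Consider the pairs $(x,p)$ such that $\XX_t(Y_t(p))=p$ and \eqref{eq:partial} holds at $(t,x,Y_t(p))$. By Proposition \ref{prop:flow} they form a set of full measure. By \eqref{eq:mcp}, this set contains both $(x,z)$ and $(y,z)$ for a.e.\ $(x,y)$. For such $(x,y)$ the function
\[
r\mapsto\dist^2(x,\XX_r(Y_t(z)))+\dist^2(y,\XX_r(Y_t(z)))
\]
is at least $\dist^2(x,y)/2$, with equality at $r=t$. Hence $U_t(x,z)+U_t(y,z)=0$. Adding \eqref{eq:half} to the same inequality for $(y,x)$, we find, for a.e.\ $(x,y)$,
\begin{equation}\label{eq:whole}
\sigma\big(U_t(x,y)+U_t(y,x)\big)\ge\dist^2(x,y)\,\F\lambda_t^{\sigma,\zeta}(x,y)+|\zeta(x)-\zeta(y)|^2 .
\end{equation}

\emph{Step 3: conclusion.} Applying Definition \ref{def:RLF}(3) to the distances from a dense sequence, we see that almost every trajectory is absolutely continuous. By \eqref{eq:partial} and \eqref{eq:compr}, for a.e.\ $(x,y)$ the function $(r,s)\mapsto\frac12\dist^2(\XX_r(x),\XX_s(y))$ has partial derivatives $U_t(\XX_t(y),\XX_t(x))$ and $U_t(\XX_t(x),\XX_t(y))$ at $(t,t)$, for a.e.\ $t$.

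If a function of two real variables is absolutely continuous in each of them, with an integrable bound on the derivative which is independent of the other, then its derivative along the diagonal is a.e.\ at most the sum of the partial derivatives \cite[Lemma 4.3.4]{AGS}. Applying this to our function and to its negative, we get
\[
\delta_t\,\partial_t\delta_t=U_t(\XX_t(x),\XX_t(y))+U_t(\XX_t(y),\XX_t(x)).
\]
So \eqref{eq:var} follows from \eqref{eq:whole} and \eqref{eq:compr}. For \eqref{eq:absvar}, take $\zeta=0$ and both signs, and note that $\partial_t\delta_t=0$ a.e.\ on $\{\delta_t=0\}$. \qed

\section{A maximal estimate along trajectories}\label{sec:max}

The only properties of the flow used in this section, besides the continuity of trajectories, are \eqref{eq:compr} and \eqref{eq:absvar}. Here and in the next section, $C$ denotes constants depending only on $K$, $N$ and $L$.

For a compact interval $I\subset[0,T]$, a point $x$ and $r>0$, define
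\begin{align*}
E_I(x,r)&:=\{y:\ \delta_t(x,y)<r\text{ for all }t\in I\},&V_I(x,r)&:=\sup_{t\in I}\m(B_r(\XX_t(x))),\\
W_I(x,r)&:=\{y:\ \delta_t(x,y)<r\text{ for some }t\in I\},&A_If(x,r)&:=\int_I\fint_{B_r(\XX_t(x))}f_t\di\m\di t .
\end{align*}
Thus $E_I$ labels the trajectories that stay in the tube of radius $r$ around that of $x$, and $W_I$ those that visit it. Since the trajectory of $x$ is compact, $\m(B_r(\XX_t(x)))$ is bounded above and away from zero in $t$. By \eqref{eq:compr},
\begin{equation}\label{eq:basic}
\m(E_I(x,r))\le L\,\m(B_r(\XX_t(x)))\quad\text{for all }t\in I,\qquad V_I(x,r)\le L\,\m(W_I(x,r)).
\end{equation}
Let $C_0$ be the doubling constant for radii at most $4$, and set $\theta:=(8L^3C_0^4)^{-1}$.

\begin{definition}
The point $x$ is \emph{coherent} on $I$ at scale $r$ if
\[
\m\big(W_I(x,r)\setminus E_I(x,4r)\big)\le\theta\,V_I(x,r).
\]
\end{definition}

In this case \eqref{eq:basic} gives $V_I(x,r)\le L\,\m(E_I(x,4r))+\frac12V_I(x,r)$. Hence, for all $t\in I$,
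\begin{gather}
V_I(x,r)\le2L\,\m(E_I(x,4r))\le2L^2\m(B_{4r}(\XX_t(x))),\label{eq:cohV}\\
\m(W_I(x,r))\le2\,\m(E_I(x,4r))\le2L\,\m(B_{4r}(\XX_t(x))).\label{eq:cohW}
\end{gather}

\subsection{Induction on scales}
Let $Z_*$ be a Borel null set such that, for $x\notin Z_*$, the function $\delta_t(x,y)$ is absolutely continuous and satisfies \eqref{eq:absvar} for a.e.\ $y$.

\begin{lemma}\label{lem:ind}
There is $\eta=\eta(K,N,L)>0$ such that the following hold for every $I$ and every $r\le1/64$.
\begin{itemize}
\item[(a)] If $x\notin Z_*$ and $\int_I\fint_{B_{4r}(\XX_t(x))}\F g_t(\XX_t(x),y)\di\m(y)\di t\le2\eta$, then $x$ is coherent on $I$ at scale $r$.
\item[(b)] If $x$ is coherent on $I$ at scale $r$ and $A_Ig(x,64r)\le2\eta$, then $x$ is coherent on $I$ at scale $4r$.
\end{itemize}
\end{lemma}

\begin{proof}
We omit $I$ and $x$ from the notation.

(a) If $y\in W(r)\setminus E(4r)$, then $\delta_t(x,y)$ crosses the interval $(r,4r)$. By \eqref{eq:absvar}, for a.e.\ such $y$,
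\[
3r\le4r\int_I\mathbf 1_{\{\delta_t(x,y)<4r\}}\,\F g_t(\XX_t(x),\XX_t(y))\di t .
\]
Integrating in $y$ and using \eqref{eq:compr} and doubling, we get
\[
\m(W(r)\setminus E(4r))\le\tfrac83\eta L\,V(4r)\le C\eta\,V(r).
\]

(b) Let $z\in E(4r)$ and $y\in W(4r)\setminus E(16r)$. There is a subinterval of $I$ at whose endpoints $\delta_t(x,y)$ takes the values $4r$ and $16r$, and in whose interior $\delta_t(x,y)<16r$. On it $\delta_t(y,z)\le20r$, while $\delta_t(y,z)<8r$ at one endpoint and $\delta_t(y,z)>12r$ at the other. So, for a.e.\ such pair,
\[
4r\le20r\int_I\mathbf 1_{\{\XX_t(y),\,\XX_t(z)\in B_{16r}(\XX_t(x))\}}\,\F g_t(\XX_t(y),\XX_t(z))\di t .
\]
Integrating in $(y,z)$ and using \eqref{eq:compr}, \eqref{eq:seg} and doubling, we get
\[
\m(E(4r))\;\m\big(W(4r)\setminus E(16r)\big)\le C\,V(r)^2A_Ig(x,64r).
\]
By \eqref{eq:cohV} it follows that $\m(W(4r)\setminus E(16r))\le C\eta\,V(r)\le C\eta\,V(4r)$.

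In both cases it suffices to choose $\eta$ with $C\eta\le\theta$.
\end{proof}

\subsection{The weak type estimate}
Set $r_k:=4^{-k}$.

\begin{proposition}\label{prop:weak}
Let $I=[a,a']\subset[0,T]$. Let $f\in L^1(I\times X)$ and $\Lambda\in L^1(I)$ be nonnegative Borel functions with
\[
g_t\le\Lambda(t)+f_t\quad\text{on }I\times X,\qquad\int_I\Lambda\di t\le\eta .
\]
Then there is a Borel set $Z$ with $\m(Z)\le C\|f\|_{L^1(I\times X)}$ such that every $x\notin Z$ satisfies $A_If(x,r_k)\le\eta$ for all $k\ge0$, and is coherent on $I$ at scale $r_k$ for all $k\ge2$.
\end{proposition}

\begin{proof}
Write $\|f\|=\|f\|_{L^1(I\times X)}$. We fix $j\ge3$ and first treat only the scales $r_k$ with $k\le j$.

\emph{Step 1: the extreme scales.} For $r\le1$ and a function $h\ge0$ on $X$,
\begin{equation}\label{eq:single}
\int_X\fint_{B_r(p)}\big(h(y)+\F h(p,y)\big)\di\m(y)\di\m(p)\le C\int_Xh\di\m .
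\end{equation}
Indeed, take a maximal $r$-separated set $\{p_i\}$. By doubling and \eqref{eq:seg} on $B_{2r}(p_i)$, the contribution of $p\in B_r(p_i)$ is at most $C\int_{B_{4r}(p_i)}h\di\m$, and these balls have bounded overlap.

Let $Z_j'$ be the union of $Z_*$ with the set of points $x$ such that
\[
\int_I\fint_{B_{4r_j}(\XX_t(x))}\F f_t(\XX_t(x),y)\di\m(y)\di t\ge\eta\qquad\text{or}\qquad\max_{0\le k\le2}A_If(x,r_k)\ge\eta .
\]
By \eqref{eq:single}, \eqref{eq:compr} and Chebyshev's inequality, $\m(Z_j')\le C\|f\|$. For $x\notin Z_j'$ and any compact interval $J\subset I$ we have
\begin{equation}\label{eq:impl}
\max_{0\le k\le j}A_Jf(x,r_k)\le\eta\quad\Longrightarrow\quad x\text{ is coherent on $J$ at the scales }r_2,\dots,r_j .
\end{equation}
Indeed, Lemma \ref{lem:ind}(a) gives the scale $r_j$. For $3\le k\le j$, Lemma \ref{lem:ind}(b) leads from $r_k$ to $r_{k-1}$, since $A_Jg(x,r_{k-3})\le2\eta$.

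\emph{Step 2: stopping.} Let $Z_j''$ be the set of $x\notin Z_j'$ with $\max_{k\le j}A_If(x,r_k)\ge\eta$, and take $x\in Z_j''$. The function $t\mapsto\max_{k\le j}A_{[a,t]}f(x,r_k)$ is continuous and vanishes at $a$. Let $\tau_x$ be the first time at which it equals $\eta$, and set $J_x=[a,\tau_x]$. Let $\varrho_x$ be a radius attaining the maximum at that time. Since $x\notin Z_j'$, we have $\varrho_x\in\{r_3,\dots,r_j\}$. By \eqref{eq:impl}, $x$ is coherent on $J_x$ at scale $4\varrho_x$.

Consider the tube
\[
Q_x:=\{(t,p):\ t\in J_x,\ p\in B_{\varrho_x}(\XX_t(x))\}.
\]
From \eqref{eq:cohW}, doubling, and the equality $A_{J_x}f(x,\varrho_x)=\eta$ we obtain
\begin{equation}\label{eq:shadow}
\m(W_{J_x}(x,4\varrho_x))\le C\inf_{t\in J_x}\m(B_{\varrho_x}(\XX_t(x)))\le\frac C\eta\iint_{Q_x}f\di\m\di t .
\end{equation}

\emph{Step 3: covering.} Choose a maximal disjoint family among the tubes $Q_x$ of radius $r_3$. Enlarge it to a maximal disjoint family by adding tubes of radius $r_4$, and continue in this way down to $r_j$. The integral of $f$ over each tube is positive, so the final family $\{Q_{x_i}\}$ is at most countable.

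For each $x\in Z_j''$, the tube $Q_x$ meets some $Q_{x_i}$ with $\varrho_{x_i}\ge\varrho_x$. Then $\delta_t(x,x_i)<2\varrho_{x_i}$ for some $t\in J_{x_i}$, and therefore $x\in W_{J_{x_i}}(x_i,4\varrho_{x_i})$. Summing \eqref{eq:shadow} over the disjoint tubes gives $\m(Z_j'')\le C\|f\|$.

\emph{Step 4: all scales.} By \eqref{eq:impl}, outside $Z_j:=Z_j'\cup Z_j''$ the conclusions hold for $k\le j$. Moreover $\m(Z_j)\le C\|f\|$ with $C$ independent of $j$. Let $Z:=\liminf_jZ_j$. Fatou's lemma gives $\m(Z)\le C\|f\|$. A point outside $Z$ lies outside infinitely many $Z_j$, so it satisfies the conclusions for all $k$.
\end{proof}

\subsection{Lebesgue points along trajectories}

\begin{corollary}\label{cor:leb}
Let $h$ be a Borel function which is integrable on $[0,T]\times B$ for every ball $B$. Then, for $\m$-a.e.\ $x$,
\begin{equation}\label{eq:leb}
\lim_{r\downarrow0}\int_0^T\fint_{B_r(\XX_t(x))}|h_t-h_t(\XX_t(x))|\di\m\di t=0 .
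\end{equation}
\end{corollary}

\begin{proof}
Trajectories are bounded, so we may assume that $h$ is integrable on $[0,T]\times X$. Let $\omega(x)$ be the upper limit of the integral in \eqref{eq:leb}. For $h'\in C_c([0,T]\times X)$, uniform continuity and doubling give
\begin{equation}\label{eq:omega}
\omega(x)\le C\sup_kA_{[0,T]}|h-h'|(x,r_k)+\int_0^T|h_t-h_t'|(\XX_t(x))\di t .
\end{equation}

Given $\eps>0$, choose $\Lambda$ with $\|(g-\Lambda)_+\|_{L^1}\le\eps$. Divide $[0,T]$ into finitely many intervals, say $M$, on each of which $\int\Lambda\le\eta$. Next, given $\beta>0$, choose $h'$ with $\beta\|h-h'\|_{L^1}\le\eps$. Apply Proposition \ref{prop:weak} on each interval, with
\[
f=(g-\Lambda)_++\beta|h-h'|.
\]
Outside a set of measure at most $C\eps$, the supremum in \eqref{eq:omega} is at most $M\eta/\beta$. Outside a set of measure at most $L\eps$, the last term in \eqref{eq:omega} is at most $1/\beta$. Hence $\m(\{\omega>(CM+1)/\beta\})\le C\eps$. Let first $\beta\to\infty$ and then $\eps\downarrow0$.
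\end{proof}

\section{Proof of Theorem \ref{th:lusin}}\label{sec:lusin}

The idea is that two coherent trajectories which are close at one time have a common companion, and so they remain close.

We may assume that $f=(g-\Lambda)_+$ is integrable. Divide $[0,T]$ into $M\le1+\eta^{-1}\int_0^T\Lambda$ consecutive compact intervals $I$ with $\int_I\Lambda\le\eta$. Let $G$ be the complement of the union of the $M$ sets given by Proposition \ref{prop:weak}. Then $\m(X\setminus G)\le C\|f\|_{L^1}$.

Fix one of the intervals $I$, points $x,y\in G$, a time $s\in I$ and $r=r_k$ with $k\ge2$. We claim that
\begin{equation}\label{eq:claim}
\delta_s(x,y)\le r/2\quad\Longrightarrow\quad\delta_t(x,y)<8r\quad\text{for all }t\in I .
\end{equation}
Let $B=B_{r/2}(\XX_s(x))$. The set $\XX_s^{-1}(B)$ has measure at least $\m(B)/L$, and it is contained in $W_I(x,r)\cap W_I(y,r)$. By \eqref{eq:cohV}, both $V_I(x,r)$ and $V_I(y,r)$ are at most
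\[
2L^2\m(B_{5r}(\XX_s(x)))\le2L^2C_0^4\,\m(B).
\]
By coherence, the part of $\XX_s^{-1}(B)$ outside $E_I(x,4r)\cap E_I(y,4r)$ therefore has measure at most $4\theta L^2C_0^4\m(B)=\m(B)/(2L)$. So $E_I(x,4r)\cap E_I(y,4r)$ is not empty, and \eqref{eq:claim} follows from the triangle inequality.

If $0<\delta_s(x,y)\le1/32$, choose $k\ge2$ with $r_k/8<\delta_s(x,y)\le r_k/2$. Then \eqref{eq:claim} gives $\delta_t(x,y)\le64\,\delta_s(x,y)$. If $\delta_s(x,y)=0$, it gives $\delta_t(x,y)=0$. Consequently, in all cases,
\[
\delta_t(x,y)\wedge1\le64\,(\delta_s(x,y)\wedge1)\qquad\text{for }s,t\in I .
\]
By \eqref{eq:cohV} and doubling, we also have $\m(B_r(\XX_t(x)))\le C\m(B_r(\XX_s(x)))$ for $s,t\in I$ and all $r\le1$. Chaining these two estimates over the $M$ intervals yields \eqref{eq:lusin} and \eqref{eq:vol}. \qed

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

Theorem \ref{th:lusin} keeps most points near $x$ in a thin tube around the trajectory of $x$. On this tube, Corollary \ref{cor:leb} allows us to freeze the coefficients in \eqref{eq:var}. The constant $\ell$ then enters only in error terms, which vanish with the radius.

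\subsection{Choice of the good points}
Apply Theorem \ref{th:lusin} with a sequence of functions $\Lambda$ for which the measures of the exceptional sets are summable. Intersecting tails of the resulting sequence of sets and using inner regularity, we find compact sets $G_1\subset G_2\subset\cdots$ whose union $G_\infty$ has full measure, and on each of which \eqref{eq:lusin} and \eqref{eq:vol} hold with some constant.

By \eqref{eq:lusin} and compactness, the trajectories issuing from $G_j$ stay in a bounded set. So for each $G=G_j$ there is $\ell\ge1$ such that
\begin{equation}\label{eq:bilip}
\ell^{-1}\dist(y,z)\le\delta_t(y,z)\le\ell\,\dist(y,z),\qquad\ell^{-1}\le\frac{\m(B_r(\XX_t(y)))}{\m(B_r(y))}\le\ell
\end{equation}
for all $y,z\in G$, $t\in[0,T]$ and $r\le1$. In particular every $\XX_s$ is injective on $G_\infty$. We define
\[
\XX_{s,t}:=\XX_t\circ(\XX_s|_{G_\infty})^{-1}\qquad\text{on }\XX_s(G_\infty),
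\]
and let $\XX_{s,t}$ be the identity elsewhere. By \eqref{eq:compr}, the $\sigma$-compact set $\XX_s(G_\infty)$ has full measure, and $\XX_{s,t}$ is the Regular Lagrangian flow started at time $s$.

Let $\mathcal D$ be a countable $\mathbb Q$-vector space of Lipschitz functions with bounded support which is dense in $W^{1,2}(X)$. The gradients of its elements generate the tangent module. Hence $\{\nabla\zeta(p):\zeta\in\mathcal D\}$ is dense in $\R^n$ for a.e.\ $p$.

By \eqref{eq:compr}, Fubini's theorem and Corollary \ref{cor:leb}, almost every $x$ has the following properties:
\begin{itemize}
\item $x$ belongs to some $G=G_j$ and is a density point of it;
\item $\int_0^Tg_t(\XX_t(x))\di t<\infty$, and $\XX_t(x)$ is regular for a.e.\ $t$;
\item \eqref{eq:leb} holds for $h=g$ and for $h=\lambda^{\sigma,\zeta}$, for all $\sigma=\pm1$ and $\zeta\in\mathcal D$.
\end{itemize}
We fix such $x$, $G$ and $\ell$, and write $x_t=\XX_t(x)$. For any of these functions $h$, set
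\[
\mathcal E^h_r(y,z):=\int_0^T\mathbf 1_{\{\XX_t(y),\,\XX_t(z)\in B_r(x_t)\}}\,\F\big(|h_t-h_t(x_t)|\big)(\XX_t(y),\XX_t(z))\di t .
\]
By \eqref{eq:compr}, \eqref{eq:seg}, \eqref{eq:bilip}, doubling and \eqref{eq:leb}, for each fixed $M\ge1$,
\begin{equation}\label{eq:error}
\iint\mathcal E^h_{Mr}\di\m\di\m=o\big(\m(B_r(x))^2\big)\qquad\text{as }r\downarrow0 .
\end{equation}

\subsection{The slope estimate}
For $\zeta\in\mathcal D$ and distinct $y,z\in G$, set
\[
q_t(y,z):=\frac{|\zeta(\XX_t(y))-\zeta(\XX_t(z))|}{\delta_t(y,z)}\le\Lip\zeta .
\]

\begin{lemma}\label{lem:freeze}
Fix $\sigma=\pm1$, $\zeta\in\mathcal D$ and $\alpha\in(0,1)$. As $r\downarrow0$,
\begin{equation}\label{eq:freeze}
\sigma\log\frac{\delta_t(y,z)}{\delta_s(y,z)}\ge\int_s^t\big\{\lambda_\tau^{\sigma,\zeta}(x_\tau)+q_\tau(y,z)^2\big\}\di\tau-o(1),
\end{equation}
uniformly in $0\le s\le t\le T$ and in $y,z\in G\cap B_r(x)$ with $\dist(y,z)\ge\alpha r$.
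\end{lemma}

\begin{proof}
Let $h=\lambda^{\sigma,\zeta}$ and $0<\eps\le\alpha/(4\ell^2)$. Since $x$ is a density point and $\m$ is locally doubling, for small $r$ the sets $G\cap B_{\eps r}(y)$ and $G\cap B_{\eps r}(z)$ have measure at least $c(\eps)\m(B_r(x))$, uniformly in $y$ and $z$. By \eqref{eq:error}, for small $r$ they contain points $y'$ and $z'$ for which Proposition \ref{prop:var} holds and $\mathcal E^h_{2\ell r}(y',z')\le\eps$.

By \eqref{eq:bilip}, the points $\XX_\tau(y')$ and $\XX_\tau(z')$ lie in $B_{2\ell r}(x_\tau)$ for all $\tau$. They are within distance $\ell\eps r$ of $\XX_\tau(y)$ and $\XX_\tau(z)$ respectively, while $\delta_\tau(y,z)\ge\alpha r/\ell\ge4\ell\eps r$. In particular $\delta_\tau(y',z')>0$. Dividing \eqref{eq:var} by $\delta_\tau(y',z')^2$ and integrating, we get \eqref{eq:freeze} for $(y',z')$, with error $\eps$.

By the same bounds, replacing $(y',z')$ with $(y,z)$ changes $\log\delta_\tau$ and $q_\tau^2$ by at most $C(\ell,\alpha,\Lip\zeta)\,\eps$. Since $\eps$ is arbitrary, the lemma follows.
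\end{proof}

To treat all initial times at once we need one more fact.

\begin{lemma}\label{lem:density}
For every $t\in[0,T]$, the compact set $\XX_t(G)$ has density one at $x_t$.
\end{lemma}

\begin{proof}
Let $I=[0,T]$, and choose $M$ so large that
\[
\log\frac{M-\ell}{\ell+1}\ge1+\int_0^Tg_\tau(x_\tau)\di\tau .
\]
Let $z\in G\cap B_r(x)$, so that $\delta_\tau(x,z)<\ell r$ for all $\tau$, and let $y\in W_I(x,r)\setminus E_I(x,Mr)$. There is an interval at whose endpoints $\delta_\tau(x,y)$ takes the values $r$ and $Mr$, and in whose interior $\delta_\tau(x,y)<Mr$. At these endpoints $\delta_\tau(y,z)\le(\ell+1)r$ and $\delta_\tau(y,z)\ge(M-\ell)r$, respectively.

We integrate the derivative of $\log\max\{\delta_\tau(y,z),(\ell+1)r\}$ over this interval and use \eqref{eq:absvar}. For a.e.\ such pair this gives
\[
\log\frac{M-\ell}{\ell+1}\le\int_0^Tg_\tau(x_\tau)\di\tau+\mathcal E^g_{Mr}(y,z),
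\]
so $\mathcal E^g_{Mr}(y,z)\ge1$. Since $\m(G\cap B_r(x))\ge\m(B_r(x))/2$ for small $r$, \eqref{eq:error} yields
\[
\m\big(W_I(x,r)\setminus E_I(x,Mr)\big)=o\big(\m(B_r(x))\big).
\]
Moreover $E_I(x,Mr)\subset B_{Mr}(x)$, and $\m(B_{Mr}(x)\setminus G)=o(\m(B_r(x)))$. By \eqref{eq:compr},
\[
\m\big(B_r(x_t)\setminus\XX_t(G)\big)\le L\,\m\big(W_I(x,r)\setminus G\big)=o\big(\m(B_r(x))\big).
\]
We conclude by the volume bound in \eqref{eq:bilip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(i)]
By \eqref{eq:bilip}, $\XX_{s,t}$ is Lipschitz on $\XX_s(G)$. By Lemma \ref{lem:density}, this set has density one at $x_s$. So the approximate slopes at $x_s$ are defined, and they are the lower and the upper limit of $\delta_t(x,y)/\delta_s(x,y)$ as $G\ni y\to x$. Apply Lemma \ref{lem:freeze} with $\zeta=0$, $z=x$, $r=2\dist(x,y)$, $\alpha=1/2$ and both signs $\sigma$.
\end{proof}

\subsection{Trajectories stay in the regular set}
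In \cite{BDS} regular points are detected by the volume density, which is specific to noncollapsed spaces. We compare tangent cones directly.

\begin{proof}[Proof of Theorem \ref{th:main}(ii)]
Fix $t$, and let $(Y,\dist_Y,\m_Y,o)$ be a measured tangent cone at $x_t$, obtained along radii $\varrho_i\downarrow0$. Given $\eps>0$, choose $s$ such that $x_s$ is regular and $|\int_s^tg_\tau(x_\tau)\di\tau|\le\eps$.

The map $\XX_t\circ(\XX_s|_G)^{-1}$ is an $\ell^2$-bi-Lipschitz bijection from $\XX_s(G)$ to $\XX_t(G)$, and it sends $x_s$ to $x_t$. By Lemma \ref{lem:density} and doubling, these sets are $o(r)$-dense in $B_r(x_s)$ and $B_r(x_t)$. Rescaled by $\varrho_i^{-1}$, they therefore converge to the whole of $\R^n$ and of $Y$. By the Arzel\`a--Ascoli theorem, along a subsequence the map and its inverse converge to a pointed bijection $\R^n\to Y$ and its inverse.

Two distinct points of $\R^n$ are limits of points $\XX_s(y_i),\XX_s(z_i)$ with $y_i,z_i\in G\cap B_{R\varrho_i}(x)$ and $\dist(y_i,z_i)\ge\varrho_i/R$, for some fixed $R$. So Lemma \ref{lem:freeze} with $\zeta=0$ shows that the limit map is $e^\eps$-bi-Lipschitz.

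Letting $\eps\downarrow0$ and using the Arzel\`a--Ascoli theorem again, we see that $Y$ is isometric to $\R^n$. Since $(Y,\dist_Y,\m_Y)$ is an $\RCD(0,N)$ space, the splitting theorem \cite{split} shows that $\m_Y$ is invariant under translation along every line. Hence it is a multiple of the Lebesgue measure.
\end{proof}

\subsection{Optimality of the exponents}
We must find pairs of nearby trajectories that stay aligned with an extremal eigendirection for a short time. Alignment is measured by the quotient $q_\tau$.

We use two results of Cheeger \cite{Cheeger}, where $\lip$ denotes the pointwise Lipschitz constant. First, $\lip\zeta=|\nabla\zeta|$ a.e.\ for Lipschitz $\zeta$. Second, almost all of $X$ is covered by countably many Borel sets $\Omega$, each equipped with a Lipschitz map $u:X\to\R^k$, with the following property. For every Lipschitz function $\psi$ and a.e.\ $x\in\Omega$ there is a unique $\xi\in\R^k$ such that
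\begin{equation}\label{eq:cheeger}
\psi(y)-\psi(x)=\xi\cdot(u(y)-u(x))+o(\dist(x,y)).
\end{equation}
By uniqueness, $\xi\mapsto\lip(\xi\cdot u)(x)$ is a norm for a.e.\ $x\in\Omega$. Recall also that, by doubling, the pointwise Lipschitz constant of a Lipschitz function can be computed along any set of density one.

\begin{proof}[Proof of Theorem \ref{th:main}(iii)]
Fix $\sigma$ and $\zeta\in\mathcal D$. We apply \eqref{eq:cheeger} to Lipschitz extensions of the functions $\psi_\tau=\zeta\circ\XX_\tau|_G$, which are uniformly Lipschitz and depend continuously on $\tau$. By Fubini's theorem we may discard a further null set of points $x$ and assume the following. For a.e.\ $\tau$, the function $\psi_\tau$ satisfies \eqref{eq:cheeger} at $x$ as $G\ni y\to x$, with a vector $\xi_\tau$ which is bounded and measurable in $\tau$. Moreover, by \eqref{eq:compr}, for a.e.\ $\tau$ we have $\lip\zeta(x_\tau)=|\nabla\zeta|(x_\tau)$, and the gradients at $x_\tau$ of the elements of $\mathcal D$ are dense in $\R^n$.

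Let $s$ be a time with these properties which is also a Lebesgue point of $\xi_\tau$, $\lambda_\tau^{\sigma,\zeta}(x_\tau)$ and $\lambda_\tau^\pm(x_\tau)$. By Lemma \ref{lem:density} there are points $y_i\in G$ with $y_i\to x$ and $q_s(x,y_i)\to|\nabla\zeta|(x_s)$. For a.e.\ $\tau>s$, \eqref{eq:cheeger} gives
\[
|\psi_\tau(y_i)-\psi_\tau(x)|\ge|\psi_s(y_i)-\psi_s(x)|-\big(\Lip(u)\,|\xi_\tau-\xi_s|+o(1)\big)\dist(x,y_i)
\]
as $i\to\infty$. By \eqref{eq:bilip} and \eqref{eq:main} it follows that
\[
\liminf_{i\to\infty}q_\tau(x,y_i)\ge e^{-\int_s^\tau g_r(x_r)\di r}\big(|\nabla\zeta|(x_s)-\ell\Lip(u)\,|\xi_\tau-\xi_s|\big)_+ .
\]
Insert this in \eqref{eq:freeze}, apply Fatou's lemma, and use that $s$ is a Lebesgue point. Writing $\ap_\sigma$ for $\ap_\pm$ when $\sigma=\pm1$, we obtain
\begin{equation}\label{eq:lower}
\liminf_{t\downarrow s}\frac{\sigma\log\ap_\sigma|D\XX_{s,t}|(x_s)}{t-s}\ge\lambda_s^{\sigma,\zeta}(x_s)+|\nabla\zeta|^2(x_s).
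\end{equation}
As $\mathcal D$ is countable, for a.e.\ $x$ and a.e.\ $s$ this holds for all $\zeta\in\mathcal D$.

Let $a\le a'$ be the extreme eigenvalues of $\sigma S_s(x_s)$, and let $e$ be a unit eigenvector for $a'$. For $v=\sqrt{a'-a}\,e$, the least eigenvalue of $\sigma S_s(x_s)-v\otimes v$ is $a$. So the right hand side of \eqref{eq:lower} tends to $a'$ as $\nabla\zeta(x_s)\to v$. Hence the lower limit in \eqref{eq:lower} is at least $a'$, which equals $\lambda_s^+(x_s)$ if $\sigma=1$ and $-\lambda_s^-(x_s)$ if $\sigma=-1$. By \eqref{eq:main}, the corresponding upper limit is at most $a'$. This proves \eqref{eq:opt}.
\end{proof}

\subsection{Proof of Corollary \ref{cor:aut}}
We argue as in \cite[Lemma 5.2]{BDS}. By \eqref{eq:main}, the slope bounds hold with
\[
h(x):=\sup_{0<t\le T}\frac1t\int_0^tg(\XX_r(x))\di r .
\]
The flow extends to $[0,2T]$, where \eqref{eq:compr} holds with constant $L^2$. By uniqueness, for each $s\in[0,T]$ and a.e.\ $x$ we have $\XX_r(\XX_s(x))=\XX_{r+s}(x)$ for all $r\in[0,T]$. So $h(\XX_s(x))$ is at most the one-dimensional maximal function of $r\mapsto\mathbf 1_{[0,2T]}(r)\,g(\XX_r(x))$, evaluated at $s$. In particular $h$ is finite a.e.

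For $1<p<\infty$, the Hardy--Littlewood inequality gives
\[
\frac TL\int h^p\di\m\le\int\!\!\int_0^Th(\XX_s(x))^p\di s\di\m\le C_p\int\!\!\int_0^{2T}g(\XX_r(x))^p\di r\di\m\le2TC_pL^2\int g^p\di\m .
\]
The case $p=\infty$ is immediate. The bound in $L^{1,\infty}$ follows in the same way from the weak type $(1,1)$ inequality on the line. \qed

\end{document}
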